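# Fundamental Gap of Convex Domains with Bounded Nonnegative Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** B. Andrews asked whether the fundamental gap of a strongly convex domain can be bounded below by controlling the curvature alone, or whether derivatives of the curvature are needed. We show that no derivatives are needed. If $0\le\sec\le K$ on a strongly convex domain of dimension $n$ and diameter $D$, then every Schrödinger operator with convex potential has gap at least $c_n(KD^2)/D^2$. The function $c_n$ is positive and tends to the Euclidean constant $3\pi^2$ as $KD^2\to0$. For the Laplacian on surfaces, we prove a bound $c/D^2$ with an absolute constant, assuming only nonnegative curvature.

## 1. Introduction

Let $(M^n,g)$ be a complete Riemannian manifold. A bounded domain $\Omega\subset M$ is *strongly convex* if any two points of $\bar\Omega$ are joined by a unique minimizing geodesic, which lies in $\bar\Omega$, and lies in $\Omega$ when its endpoints do. For $V\in C^\infty(\bar\Omega)$, let $\lambda_1<\lambda_2$ be the lowest Dirichlet eigenvalues of $-\Delta+V$. Their difference $\Gamma=\lambda_2-\lambda_1$ is the *fundamental gap*. We write $D$ for the diameter of $\Omega$.

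In $\mathbb R^n$, Andrews and Clutterbuck [AC] proved the sharp bound $\Gamma\ge3\pi^2/D^2$ for convex $V$. For the Laplacian on the sphere, the same bound is due to Seto–Wang–Wei [SWW], He–Wei [HW] and Dai–Seto–Wei [DSW]. Khan and Nguyen [KN] showed that any negative sectional curvature produces small convex domains with $\Gamma D^2$ arbitrarily small.

Andrews [A] asked whether control of the curvature gives a lower bound on a strongly convex manifold, or whether its higher derivatives must be controlled as well (see also [KT, Question 6.2]). In this paper, we answer this question in every dimension.

**Theorem 1.1.** *For each $n\ge2$ there is a nonincreasing function $c_n:(0,\infty)\to(0,3\pi^2]$ with the following properties.*

*(a) If $\Omega\subset M^n$ is strongly convex, $0\le\sec\le K$ on $\Omega$ with $K>0$, and $V$ is convex, then*
$$\Gamma\ge\frac{c_n(KD^2)}{D^2}.$$

*(b) $c_n(\kappa)\to3\pi^2$ as $\kappa\to0$.*

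**Corollary 1.2.** *For each $\varepsilon>0$ there is $d(n,\varepsilon)>0$ such that, in every $M^n$ with $0\le\sec\le1$, all strongly convex domains with $D\le d(n,\varepsilon)$ and all convex potentials satisfy $\Gamma\ge(3\pi^2-\varepsilon)/D^2$.*

On surfaces the upper curvature bound can be removed. Whether positive curvature alone suffices there was left open in [KT, Section 6].

**Theorem 1.3.** *There is an absolute constant $c>0$ such that the Dirichlet Laplacian has $\Gamma\ge c/D^2$ on every compact connected surface with nonnegative curvature and nonempty smooth convex boundary.*

**Remark 1.4.** (a) The estimates of [KNTW, KTW] for positively curved surfaces assume inequalities involving second derivatives of the curvature. Those of [OSW] assume an interior rolling ball condition. In [KTW], even $\mathbb S^2\times\mathbb S^2$ and $\mathbb{CP}^n$ are listed as open. For $\mathbb{CP}^n$, Xia [X] and Cho [C] recently obtained explicit bounds when the boundary curvature has a specified positive lower bound. Theorem 1.1 needs no such assumption and no pinching.

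(b) Our constants are not explicit, and Theorem 1.1(b) is proved by compactness. We do not prove $\Gamma\ge3\pi^2/D^2$ for positive $KD^2$, so the sharp spherical theorem is not a special case. The constant in Theorem 1.3 is at most $\pi^2$, as short flat cylinders show.

The sharp estimates above rest on pointwise log-concavity of the ground state, proved by maximum principles in which derivatives of the curvature appear. We obtain Theorem 1.1 from an integrated substitute.

Call $(\Omega,V,U)$ *admissible* if:

- $\Omega=\{\Phi<0\}$ is strongly convex, with $\Phi$ smooth and $\operatorname{Hess}\Phi>0$ near $\bar\Omega$;
- $V\ge0$ is convex;
- $U$ is smooth, $0\le U\le1$ and $\operatorname{Hess}U\ge g$ on $\bar\Omega$.

For $m>0$, let $\phi_m$ be the positive normalized ground state of
$$H_m=-\Delta+V+\tfrac14\operatorname{Scal}+m^2U .$$
Put
$$\mu_m=\phi_m^2\,dv=e^{-f}dv,\qquad S=\operatorname{Ric}+\operatorname{Hess}f,\qquad \bar m=\max\{1,m\}.$$
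Let $\rho$ be the distance to $\partial\Omega$, and $N=\{\rho\ge\delta\}$.

**Theorem 1.5.** *There are $K_n,C>0$, depending only on $n$, with the following property. Suppose $(\Omega,V,U)$ is admissible, $0\le\sec\le K\le K_n$ and $m^2\ge C\sqrt K$. Then for all small $\delta$, every vector field $X$ on $N$ satisfies*
$$\int_NS(X,X)\,d\mu_m\ge\big(\sqrt2\,m-CK^{1/4}\bar m\big)\|X\|^2-C\sqrt K\,\|X\|\,\|\nabla X\|, \tag{1.1}$$
*with norms in $L^2(N,\mu_m)$.*

The term $\frac14\operatorname{Scal}$ comes from Perelman [P]. With it, the derivatives of curvature enter the equation for $S$ only as a weighted double divergence, which can be moved onto a test tensor. We then differentiate a penalized functional along an auxiliary flow, in the spirit of Bakry–Émery (see [BGL]) and of the flow interchange method [MMS]. The deformation from a small domain goes back to [SWYY] and is used in [KNTW].

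Section 2 contains the preliminaries and an outline. Sections 3 and 4 prove Theorem 1.5. Sections 5 and 6 prove the two parts of Theorem 1.1, the second with the help of Appendix A. Section 7, which does not use Sections 3–6, proves Theorem 1.3.

## 2. Preliminaries and outline of the proof of Theorem 1.1

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$.

### 2.1. Preliminaries

On a convex domain with $\sec\ge0$, the function $\rho$ is concave [CG], hence superharmonic. This gives Hardy's inequality
$$\int\theta^2/\rho^2\le4\int|\nabla\theta|^2,\qquad\theta\in H^1_0. \tag{2.1}$$
Bishop–Gromov comparison holds inside the domain, and the scale-invariant Poincaré, Sobolev and Harnack inequalities hold on interior balls [SC]. If $v>0$ and $(-\Delta+V)v\ge\kappa v$, testing with $\theta^2/v$ gives
$$\int|\theta\nabla\log v-\nabla\theta|^2\le\int|\nabla\theta|^2+(V-\kappa)\theta^2,\qquad\theta\in H^1_0. \tag{2.2}$$

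Let $\Omega$ be strongly convex with $0\le\sec\le K$, and let $d_x$ be the distance from $x\in\bar\Omega$. Where $Kd_x^2\le1$, the function $d_x^2$ is smooth on $\bar\Omega$ and
$$|\operatorname{Hess}(d_x^2/2)-g|\le CKd_x^2. \tag{2.3}$$
If $Kr^2$ is small, then $\Omega\cap B(x,r)$ is exhausted by domains $\{\Phi<0\}$ of the admissible type. To see this, smooth the strictly convex function $\max\{-\rho,d_x^2-r^2\}+\varepsilon d_x^2$ by [GW], take sublevel sets, and let $\varepsilon\to0$. Dirichlet eigenvalues converge along such an exhaustion.

Now let $(\Omega,V,U)$ be admissible. The conditions on $U$ give $\operatorname{diam}\Omega\le3$. Write $\nabla^f_i=\nabla_i-f_i$ for the weighted divergence $\operatorname{div}_f$, and $\Delta_f=\nabla_i^f\nabla_i$. Our convention is $\sec(e_i,e_j)=R_{ijij}$, and we put $\operatorname{Rm}(Q)_{jk}=R_{jikl}Q_{il}$. Since $\sec\ge0$, we have $\operatorname{Rm}(Q)\ge0$ whenever $Q\ge0$.

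**Lemma 2.1.** *With $\mathcal R_{jk}=\nabla^f_i\nabla^f_lR_{jikl}$,*
$$\Delta_fS=S^2-\operatorname{Rm}(S)-2\operatorname{Hess}(V+m^2U)+\mathcal R. \tag{2.4}$$

*Proof.* The eigenvalue equation says that $\operatorname{Scal}+2\Delta f-|\nabla f|^2+4(V+m^2U)$ is constant. The Bianchi and Ricci identities give
$$\nabla_iS_{jk}-\nabla_jS_{ik}=-\nabla^f_lR_{ijkl},$$
$$\nabla_i^fS_{ij}=\tfrac12\nabla_j(\operatorname{Scal}+2\Delta f-|\nabla f|^2)=-2\nabla_j(V+m^2U).$$
Apply $\nabla^f_i$ to the first identity, and use
$$\nabla^f_i\nabla_jS_{ik}=\nabla_j\nabla_i^fS_{ik}+(S^2)_{jk}-\operatorname{Rm}(S)_{jk}.\qquad\square$$

Near $\partial\Omega$ the function $\phi_m/\rho$ is smooth and positive. For small $\delta$, the boundary $\partial N$ is strictly convex. On it, with outward normal $\nu$,
$$\nabla_\nu S=4\rho^{-3}d\rho\otimes d\rho-2\rho^{-2}\operatorname{Hess}\rho+O(\rho^{-1})\ge c_0\delta^{-2}g,\qquad|\nabla f|\le C_0/\delta. \tag{2.5}$$
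The constants $c_0,C_0$ depend on the data, but are uniform in compact smooth families.

For $1$-forms $Y,P$ on $N$ with values in symmetric $2$-tensors and $Y_\nu=P_\nu=0$, two integrations by parts give Reilly's formula, with respect to $\mu_m$:
$$\int\langle\operatorname{div}_fY,\operatorname{div}_fP\rangle=\int\Big(\langle\nabla_lY_i,\nabla_iP_l\rangle+S(Y,P)+O(K|Y||P|)\Big)+\int_{\partial N}\mathrm{II}(Y,P). \tag{2.6}$$
Here $S(Y,P)=S_{il}\langle Y_i,P_l\rangle$, and similarly for $\mathrm{II}$. Its scalar version gives the following criterion:
$$\int_N S(X,X)\ge\kappa\|X\|^2-\|\nabla X\|^2\ \text{ for all }X\text{ and all small }\delta\quad\Longrightarrow\quad\operatorname{gap}(-\Delta_f)\ge\kappa. \tag{2.7}$$
Indeed, take for $X$ the gradient of the first nonconstant Neumann eigenfunction on $N$, and let $\delta\to0$. Multiplication by $\phi_m$ identifies the gaps of $-\Delta_f$ and $H_m$.

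### 2.2. Outline of the proof

(I) Assuming an entropy inequality for $\mu_m$, we show that a penalized infimum $\sigma$ of $S$ cannot be close to zero. See Section 3.

(II) Positivity of $\sigma$ for the larger values of $m$ implies that entropy inequality. A continuity argument, starting from a small domain and decreasing $m$, proves Theorem 1.5. See Section 4.

(III) The resulting local estimates exclude a high energy barrier between the nodal domains of a second eigenfunction. This gives Theorem 1.1(a). See Section 5.

(IV) As $KD^2\to0$, the ground state measures converge to that of a Euclidean operator with convex potential, to which [AC] applies. See Section 6.

## 3. The penalized curvature functional

In this section, we prove the basic dichotomy, Proposition 3.1. All integrals are over $N$ with respect to $\mu_m$. We assume that for some $A\ge1$,
$$\int q\log^2q\le A\Big(\bar m^2+\int\frac{|\nabla q|^2}{q}\Big)\qquad\text{whenever }q>0,\ \int q=1. \tag{3.1}$$

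For a smooth symmetric $2$-tensor $Q\ge0$ with $q=\operatorname{tr}Q>0$, put
$$T=\frac Qq,\quad W=\frac{\nabla Q}q,\quad w=\frac{\nabla q}q,\quad r=|W|,\quad Y=\frac W{1+r},\quad\Psi=r-\log(1+r).$$
As a function of $W$, $\Psi$ is $C^2$ with gradient $Y$, and its Hessian has eigenvalues $(1+r)^{-1}$ and $(1+r)^{-2}$. Hence
$$\langle\nabla Y,\nabla W\rangle\ge\frac{|\nabla W|^2}{(1+r)^2},\qquad|\nabla Y|\le\frac{|\nabla W|}{1+r}. \tag{3.2}$$
With $b=\sqrt K$, define
$$F(Q)=\int\langle S,Q\rangle+b\int q\big(\log q+|T|^2+\Psi\big),\qquad\sigma=\inf_{\int q=1}F(Q).$$
By Jensen's inequality, $\sigma$ is at least the minimum over $N$ of the least eigenvalue of $S$.

Since $|T|\le1$ and $\Psi\le r$, every $C^1$ tensor $\tilde Q\ge0$ with trace $\tilde q$ and mass $a=\int\tilde q$ satisfies, by approximation,
$$\int\langle S,\tilde Q\rangle\ge(\sigma-b)a-b\int\tilde q\log(\tilde q/a)-b\int|\nabla\tilde Q|. \tag{3.3}$$
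Taking $\tilde Q=X\otimes X$ and using (3.1), we obtain
$$\int S(X,X)\ge\sigma\|X\|^2-C\sqrt{AK}\big(\bar m\|X\|^2+\|X\|\|\nabla X\|\big). \tag{3.4}$$

**Proposition 3.1.** *Suppose (3.1) holds, $K\le K_0(n,A)$, and $\delta$ is small in terms of the constants in (2.5) and smooth bounds on the data. Then*
$$\sigma^2\ge2m^2-CA\sqrt K\,\bar m^2 .$$

*Proof.* We may assume $\sigma^2<2m^2$. Evolve an almost minimizer by the linear system
$$\partial_tQ=\mathcal LQ:=\Delta_fQ-SQ-QS+\operatorname{Rm}(Q),\qquad\nabla_\nu Q=0,$$
and normalize to $\int q=1$.

The Neumann heat semigroup averages parallel translates, so it preserves $Q\ge0$. The ODE given by the remaining terms also does, because $\operatorname{Rm}(Q)\ge0$. This is the only place in this proof where the sign of the curvature is used. Hence the flow preserves $Q\ge0$, and then $q>0$.

We claim that while $|F|\le2\bar m$,
$$\frac{dF}{dt}\le F^2-2m^2+CAb\,\bar m^2. \tag{3.5}$$
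If the proposition failed, (3.5) would drive $F$ below $\sigma$. So it suffices to prove (3.5). Put
$$I=\int qr^2,\qquad J=\int q\frac{|\nabla W|^2}{(1+r)^2},\qquad\Xi=\bar m^2+I+J.$$
Note that $|w|\le\sqrt n\,r$ and $\int q|\nabla W|\le C\Xi$.

*Step 1: the first variation.* Let
$$G=(\log q)g+2T-|T|^2g-\operatorname{div}_fY+\big(\Psi-\langle Y,W\rangle\big)g,\qquad Z=bG-Fg.$$
Then $\int\langle S+bG,Q\rangle=F$, and along the normalized flow
$$\frac{dF}{dt}=\int\langle S+Z,\mathcal LQ\rangle .$$

*Step 2: the term containing $S$.* By (2.4) and the convexity of $V$,
$$\int\langle S,\mathcal LQ\rangle\le-2m^2-\int\langle S^2,Q\rangle+\int\langle\mathcal R,Q\rangle-\int_{\partial N}\langle\nabla_\nu S,Q\rangle.$$
Integrate the term containing $\mathcal R$ by parts twice. The interior contribution is at most
$$CK\int|\nabla^2Q|\le CK\int q(|\nabla W|+r^2)\le CK\Xi.$$
The boundary contributions involve $\nu_i\nabla_l^fR_{jikl}Q_{jk}$ and $\nu_lR_{jikl}\nabla_iQ_{jk}$. In the second, the derivative of $Q$ is tangential, so we can integrate by parts on $\partial N$. Both are then $O(\delta^{-1})\int_{\partial N}q$, and (2.5) absorbs them. Thus
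$$\int\langle S,\mathcal LQ\rangle\le-2m^2-\int\langle S^2,Q\rangle+CK\Xi. \tag{3.6}$$

*Step 3: the dissipation.* The first three terms of $G$ contribute
$$-\int q\big(|w|^2+2|\nabla T|^2\big)\le-I/2$$
to $\int\langle G,\Delta_fQ\rangle$, since $W=\nabla T+w\otimes T$.

For the fourth term, use (2.6) with $P=\nabla Q=qW$ and
$$\nabla_iP_l=q(\nabla_lW_i+w_lW_i)+O(Kq).$$
The resulting term $-\int q\,w_l\langle\nabla_lY,W\rangle$ cancels the contribution of the last term of $G$, because $\nabla_l(\Psi-\langle Y,W\rangle)=-\langle\nabla_lY,W\rangle$. By (3.2),
$$\int\langle Z,\Delta_fQ\rangle\le b\Big(-\frac I2-J-\int qS(W,Y)-\int_{\partial N}q\,\mathrm{II}(W,Y)+CK\Xi\Big). \tag{3.7}$$

*Step 4: the quadratic terms.* Since $Q\ge0$,
$$-\langle S^2,Q\rangle-\langle Z,SQ+QS\rangle\le\langle Z^2,Q\rangle.$$
By (3.1), $|\int\langle G,Q\rangle|\le C\sqrt A(\bar m+\sqrt I)$. Expanding $Z^2$, we get
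$$\int\langle Z^2,Q\rangle+\int\langle Z,\operatorname{Rm}(Q)\rangle\le F^2+\frac b8I+CAb\,\bar m^2+2b^2\int q|G|^2. \tag{3.8}$$
Next, $|\Psi-\langle Y,W\rangle|\le r$. Using (3.1), and (2.6) for the form $\sqrt q\,Y$,
$$\int q|G|^2\le CA\Xi+4\int|\operatorname{div}_f(\sqrt q\,Y)|^2\le CA\Xi+4\int qS(Y,Y)+4\int_{\partial N}q\,\mathrm{II}(Y,Y). \tag{3.9}$$

*Step 5: conclusion.* For $b\le1/8$, the tensor
$$\tilde Q_{ij}=q\Big(\frac1{1+r}-\frac{8b}{(1+r)^2}\Big)\langle W_i,W_j\rangle$$
is nonnegative. The boundary terms in (3.7) and (3.9) therefore combine to $-b\int_{\partial N}\langle\mathrm{II},\tilde Q\rangle\le0$. Adding (3.6)–(3.9), and recalling $K=b^2$,
$$\frac{dF}{dt}\le F^2-2m^2+CAb\,\bar m^2-\frac{3b}8(I+J)+CAb^2\Xi-b\int\langle S,\tilde Q\rangle .$$
We have
$$\tilde q\le qr,\qquad|\nabla\tilde Q|\le Cq(r^2+|\nabla W|),\qquad\tilde q\log_+\tilde q\le q(\log^2q+2r^2).$$
So (3.3), (3.1) and $\sigma\ge-2\bar m$ give
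$$-\int\langle S,\tilde Q\rangle\le3\bar m\sqrt I+CAb\,\Xi\le\frac I8+18\bar m^2+CAb\,\Xi.$$
If $CAb\le1/4$, the terms containing $I$ and $J$ have nonpositive sum. This proves (3.5). $\square$

## 4. Proof of Theorem 1.5

In this section, we remove assumption (3.1). The local estimates needed later are collected in Corollary 4.4. Take $K$ so small that $\frac14\operatorname{Scal}\le1$. Put
$$\mathcal H(\theta)=\int|\nabla\theta|^2+V\theta^2,\qquad\mathcal E_m(a)=\int|\nabla a|^2d\mu_m,$$
and let $\lambda$ be the first eigenvalue of $-\Delta+V$. For $k\ge1$, a *$k$-state* is a function $0\le\theta\in H_0^1(\Omega)$ with $\int\theta^2=1$ and $\mathcal H(\theta)\le\lambda+k^2$.

Since $\phi_m$ is comparable to $\rho$, we have $a\phi_m\in H^1_0$ for all $a\in H^1(\mu_m)$. If $\theta=a\phi_m$ has unit norm and $m\le k$, then
$$|\mathcal E_m(a)-(\mathcal H(\theta)-\lambda)|\le2k^2. \tag{4.1}$$
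We consider a Faber–Krahn property and a Beckner inequality.

$(F_k)$: $\ \mu_m(\{\theta>0\})\ge e^{-A_0k}$ for all $2k$-states $\theta$ and all $0<m\le k$.

$(B_k)$: $\ \displaystyle\int a^2d\mu_k-\Big(\int a^{\frac2{1+\alpha}}d\mu_k\Big)^{1+\alpha}\le\frac{\mathcal E_k(a)}{50k^2}$ for all $a\ge0$, where $\alpha=\dfrac1{200k}$.

**Lemma 4.1.** *There is $A_0=A_0(n)$ such that $(F_k)$ holds if either (i) $k^2\ge\lambda+\max V$, or (ii) $(B_k)$ holds. In case (ii), let $v>0$ satisfy $(-\Delta+V)v\ge(\lambda-2k^2)v$, and put $h=\log(v/\phi_k)$. Then*
$$\int e^{|h-\bar h|/2}d\mu_k\le e^{Ck},\qquad\bar h=\int h\,d\mu_k. \tag{4.2}$$

*Proof.* (i) Both $\theta$ and $\phi_m$ have Dirichlet integral at most $5k^2$. By (2.1), each has at least half of its mass in $\{\rho\ge1/(7k)\}$. Since $|\Delta\phi_m|\le3k^2\phi_m$, a Harnack chain gives $\phi_m^2\ge e^{-Ck}/|\Omega|$ on the convex set $\{\rho\ge1/(14k)\}$.

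Cover $\{\rho\ge1/(7k)\}$ by balls of radius $1/(30k)$ whose doubles have bounded overlap. One of these balls $B$ satisfies
$$0<\int_{2B}\big(|\nabla\theta|^2+k^2\theta^2\big)\le Ck^2\int_B\theta^2.$$
The Sobolev inequality gives $|\{\theta>0\}\cap2B|\ge c|B|\ge ck^{-n}|\Omega|$. This proves $(F_k)$.

(ii) Let $\theta=a\phi_k$ be a $2k$-state, so that $\mathcal E_k(a)\le6k^2$. The function $(a-\frac12)_+$ has norm at least $\frac12$. Applying $(B_k)$ and Hölder's inequality to it, we get $1-\mu_k(a>\frac12)^\alpha\le24/50$. Hence
$$\mu_k(\theta>\phi_k/2)\ge e^{-Ck}. \tag{4.3}$$

To prove (4.2), we combine Moser's logarithmic estimate with Herbst's argument. By (2.2),
$$\int|a\nabla h-\nabla a|^2d\mu_k\le\mathcal E_k(a)+4k^2\int a^2d\mu_k\qquad\text{for all }a\in H^1(\mu_k).$$
The choice $a=1$ shows that $h$ has finite energy, so $h\in L^2(\mu_k)$.

Let $\hat h$ be a bounded truncation of $h$, and put $z(p)=\int e^{p\hat h}d\mu_k$ for $|p|\le\frac12$. The choice $a=e^{p\hat h/2}$ gives
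$$(1-p)\int a^2|\nabla\hat h|^2d\mu_k\le4k^2z(p),$$
and so $\mathcal E_k(a)\le2p^2k^2z(p)$. With $p'=p/(1+\alpha)$, inequality $(B_k)$ yields
$$\frac{\log z(p)}{|p|}\le\frac{\log z(p')}{|p'|}+|p|.$$
Iterating, $\log z(p)\le p\int\hat h\,d\mu_k+Ckp^2$. Take $p=\pm\frac12$ and remove the truncation. This gives (4.2).

Now take $v=\phi_m$ with $m\le k$. It is itself a $2k$-state, so (4.3) and (4.2) give $\bar h\ge-Ck$. Using them again, $h\ge-Ck$ on a subset of $\{\theta>0\}$ whose $\mu_k$-measure is at least $e^{-Ck}$. Since $\mu_m=e^{2h}\mu_k$, property $(F_k)$ follows. $\square$

**Lemma 4.2.** *If $(F_k)$ holds for all $k\ge2\bar m$, then*
$$\int a^2\log^2(a^2)\,d\mu_m\le C\big(\bar m^2+\mathcal E_m(a)\big)\qquad\text{whenever }\int a^2d\mu_m=1. \tag{4.4}$$
*Moreover, (3.1) holds for small $\delta$ with $A=A(n)$.*

*Proof.* The function $a_j=\min\{(|a|-2^j)_+,2^j\}$ vanishes outside a set of measure at most $4^{-j}$. For $j\ge2A_0\bar m$, apply $(F_k)$ with $k=j/A_0$, together with (4.1). This gives
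$$\mathcal E_m(a_j)\ge k^2\int a_j^2\,d\mu_m\ge cj^24^j\mu_m(|a|\ge2^{j+1}).$$
Summing over $j$ proves (4.4).

For (3.1), extend $\sqrt q$ from $N$ to $\Omega$ by the reflection $\rho\mapsto2\delta-\rho$. For small $\delta$, this multiplies the norm and the energy by at most an absolute constant, because $\phi_m/\rho$ is smooth and positive near $\partial\Omega$. $\square$

From now on we fix this value of $A$.

**Lemma 4.3.** *Let $m\ge1$ and $K\le K_n$. If (3.1) holds and $\sigma\ge m$ for all small $\delta$, then $(B_m)$ holds.*

*Proof.* Let $\alpha=1/(200m)$. For small $K_n$, (3.4) gives
$$\int S(X,X)+\frac\alpha2\|\nabla X\|^2\ge\frac m2\|X\|^2.$$
Normalize the measure on $N$, and let $u>0$ solve the Neumann heat equation for $\Delta_f$. Put
$$X=u^{(\alpha-1)/2}\nabla u,\qquad\Theta=\nabla^2u-(1-\alpha)\frac{du\otimes du}u.$$
Bochner's formula and the convexity of $\partial N$ give
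$$\frac d{dt}\|X\|^2\le-2\int\Big[u^{\alpha-1}\Big(|\Theta|^2+\frac{\alpha(1-\alpha)}2\frac{|\nabla u|^4}{u^2}\Big)+S(X,X)\Big].$$
Also $|\nabla X|^2\le u^{\alpha-1}\big(2|\Theta|^2+\frac12|\nabla u|^4/u^2\big)$. Hence $\frac d{dt}\|X\|^2\le-m\|X\|^2$.

Now integrate $\frac d{dt}\int u^{1+\alpha}=-\alpha(1+\alpha)\|X\|^2$ over $t\ge0$, with initial value $u=a^{2/(1+\alpha)}$. This gives the inequality on $N$ with constant $4\alpha/m=1/(50m^2)$. Let $\delta\to0$. $\square$

*Proof of Theorem 1.5.* Choose $K_n$ so small that Proposition 3.1 gives $|\sigma|>m$ whenever $m\ge1$ and (3.1) holds.

For fixed $\delta$, the number $\sigma$ is continuous under smooth variations of the domain and of $m$. Indeed, $S$ is bounded on $N$, so the penalty terms of almost minimizers are bounded. Transplanting an almost minimizer to nearby data then changes $F$ by $o(1)$. Along a compact family, $\delta$ can be chosen uniformly.

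Let $\Omega_t=\{\Phi<t\}$. Take $t_0=\min\Phi+\ell^2$ and $m_1^2=\lambda(\Omega_{t_0})+\max V$, so that $m_1$ is of order $1/\ell$ as $\ell\to0$. After rescaling by $1/\ell$, the domain $\Omega_{t_0}$ converges smoothly to a Euclidean ellipsoid, and the potential of $H_{m_1}$ converges to a constant. The ground state of an ellipsoid is uniformly log-concave [AC]. Together with the expansion at the boundary, this shows that $S$ is bounded below by a positive multiple of $\ell^{-2}g$. So for small $\ell$ we have $\sigma>m_1$ for the pair $(\Omega_{t_0},m_1)$.

For $t_0\le t\le0$, Lemma 4.1(i) gives $(F_k)$ on $\Omega_t$ for all $k\ge m_1$. By Lemma 4.2, Proposition 3.1 and continuity, $\sigma>m_1$ for $(\Omega,m_1)$.

We now decrease $m$. Suppose that (3.1) and $\sigma>m$ hold on $\Omega$ for all $m\in[m',m_1]$ and all small $\delta$, where $m'\ge1$. Lemmas 4.3 and 4.1 give $(F_k)$ for all $k\ge m'$. Lemma 4.2 then gives (3.1) for $m\ge\max\{m'/2,1\}$, with the same constant $A$. By continuity, $\sigma>m$ on this larger interval.

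After finitely many steps we reach $m=1$. Since $m_1$ can be taken arbitrarily large, $(F_k)$ and $(B_k)$ hold for all $k\ge1$, and (3.1) holds for all $m>0$. Using continuity once more,
$$\sigma\ge\big(2m^2-C\sqrt K\,\bar m^2\big)^{1/2}$$
as long as the expression in parentheses is positive. Now (1.1) follows from (3.4). $\square$

For a compactly supported state $\theta$ and a continuous function $v>0$, put
$$L(\theta,v)=\int\theta^2\log(v/\theta).$$

**Corollary 4.4.** *Let $K\le K_n$, with $K_n$ decreased if necessary. The following hold for admissible data, and for domains exhausted by admissible ones.*

*(a) For $m\ge1$, the operator $-\Delta+V+m^2U$ has gap at least $m/2$.*

*(b) If $\theta,\theta'$ are compactly supported $k$-states and $v>0$ satisfies $(-\Delta+V)v\ge(\lambda-2k^2)v$, then $|L(\theta,v)-L(\theta',v)|\le Ck$.*

*Proof.* Part (a) follows from (1.1) and (2.7), since removing $\frac14\operatorname{Scal}$ changes the gap by at most $CK$.

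For (b), write $\theta=a\phi_k$. By (4.4), $0\le\int a^2\log a^2\,d\mu_k\le Ck$. The entropy inequality and (4.2) give $\int a^2|h-\bar h|\,d\mu_k\le Ck$. Hence $|L(\theta,v)-\bar h|\le Ck$, and likewise for $\theta'$.

Both statements pass to the limit along an exhaustion, with $k+1$ in place of $k$. $\square$

## 5. Proof of Theorem 1.1(a)

In this section, we pass from the local estimates to domains of any diameter. Rescale so that $K\le K_n$ and $D=\max\{1,(KD^2/K_n)^{1/2}\}$, and add a constant to make $V\ge0$. By (2.3), Corollary 4.4 applies to $\Omega'=\Omega\cap B(x_0,\frac12)$ with $U=d_x^2$, for $x_0\in\bar\Omega$ and $x\in\bar\Omega'$.

Fix $s=1/100$, and define
$$e(x)=\lambda_1(\Omega\cap B(x,s))-\lambda_1(\Omega)\ge0,\qquad x\in\bar\Omega.$$
An *$r$-chain* is a finite sequence in $\bar\Omega$ whose steps have length at most $r$. Its *level* is the maximum of $e$ on it.

**Lemma 5.1.** *(a) If $d(x,y)\le12s$, then $x$ and $y$ are joined by a $4s$-chain of level at most $\max\{e(x),e(y)\}+C$.*

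*(b) There is $c\in(0,1)$ such that each $x$ has a point $x'$ within distance $4s$ with*
$$e(x')\le(1-c)e(x)+c\,e(y)+C\qquad\text{whenever }d(x,y)\le12s.$$

*Proof.* Fix $\Omega'$ and put $e'=\lambda_1(\Omega')-\lambda_1(\Omega)$. For $d(x,x_0)\le12s$, let $\phi$ be the normalized ground state of $-\Delta+V+m^2d_x^2$ on $\Omega'$. Call $z$ a *center* if $\phi^2$ has more than half of its mass in $B(z,s/2)$.

Centers exist for $m\ge m_0(n)$. Indeed, some ball of radius $s/4$ has mass at least $1/C$, and we apply the Poincaré inequality of Corollary 4.4(a) to the distance from that ball. Two centers of $\phi$ are at distance at most $s$, and being a center is an open condition in $(x,m)$. So every path of parameters gives an $s$-chain of centers.

Cutting $\phi$ off to $B(z,s)$ increases its Rayleigh quotient by at most $C$. Therefore
$$e(z)+m^2\big(d(x,z)-s\big)_+^2\le\min\{e(x)+m^2s^2,\ e'+m^2\}+C. \tag{5.1}$$
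In particular, $d(x,z)\le3s$ for large $m$. Follow a chain of centers from $m=m_0$ upwards, and stop at the first point $x'$ with $d(x,x')\le4s$.

If $x'$ is the initial point, then $e(x')\le e'+C$. Otherwise all the centers so far satisfy $d(x,z)\ge3s$, and hence $e(z)\le e(x)-3m^2s^2+C$. Combine this for $x'$ with $e(x')\le e'+m^2+C$ to eliminate $m$. In both cases, since $e'\le e(x)$,
$$e(x')\le(1-c)e(x)+c\,e'+C,\qquad c=\frac{3s^2}{1+3s^2}.$$
Taking $x_0=x$ proves (b).

For (a), follow this chain back from $x$ to $m=m_0$. Then keep $m=m_0$ and move the parameter $x$ along a geodesic to $x_0$. By (5.1), this joins $x$ to a fixed center for $(x_0,m_0)$, at level at most $e(x)+C$. Apply this to both given points, with $x_0$ equal to one of them. $\square$

*Proof of Theorem 1.1(a).* Constants now depend on $n$ and an upper bound for $D$. We may assume $\Gamma\le1$. Let $\theta_\pm$ be the normalized positive and negative parts of a second eigenfunction, so that $\mathcal H(\theta_\pm)=\lambda_2$.

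Use a partition of unity by at most $C$ balls of radius $s$, and approximate from below. We obtain points $x_\pm$ and compactly supported states $\hat\theta_\pm\le C\theta_\pm$ in $\Omega\cap B(x_\pm,s)$, with $\mathcal H(\hat\theta_\pm)\le\lambda_1+C$. In particular, $e(x_\pm)\le C$.

Let $a_*$ be the infimum of the levels of $12s$-chains from $x_+$ to $x_-$. We claim that $a_*\le C$. By Lemma 5.1(a), there is a $4s$-chain $x_+=x_0,\dots,x_l=x_-$ of level at most $a=a_*+C$. After removing shortcuts, alternate points are $4s$-separated, so $l\le C$ by volume comparison.

Keep the endpoints, and replace each other $x_i$ by the point $x_i'$ of Lemma 5.1(b). The result is a $12s$-chain. Taking $y=x_{i-1}'$, we get
$$a-e(x_i')\ge c\big(a-e(x'_{i-1})\big)-C.$$
Hence $e(x'_i)\le a-c^{\,l}(a-e(x_+))+C$ for $0<i<l$. The new chain has level at least $a_*$, and the claim follows.

Now let $v=(-\Delta+V-\lambda_1+1)^{-1}\theta_+>0$. The maximum principle on $\{\theta_+>0\}$ gives $v\ge\theta_+/2$. The spectral theorem gives $\|v-\theta_+\|^2\le\Gamma$. Since $\hat\theta_-\theta_+=0$, Jensen's inequality yields
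$$L(\hat\theta_+,v)\ge-C,\qquad L(\hat\theta_-,v)\le\log\int\hat\theta_-v\le\tfrac12\log\Gamma.$$
For $0<i<l$, choose a compactly supported state in $\Omega\cap B(x_i,s)$ with energy at most $\lambda_1+C$. Use $\hat\theta_\pm$ at the endpoints. Corollary 4.4(b) on $\Omega\cap B(x_i,\frac12)$ compares consecutive states. Summing, we find $|L(\hat\theta_+,v)-L(\hat\theta_-,v)|\le C$, so $\Gamma\ge c$.

Define $c_n(\kappa)$ as the infimum of $\Gamma D^2$ over all data with $KD^2\le\kappa$. We have shown that it is positive. Thin Euclidean boxes show that it is at most $3\pi^2$. $\square$

## 6. Proof of Theorem 1.1(b)

In this section, we identify the limit as $KD^2\to0$. Let $(\Omega_j,V_j)$ be a sequence with diameters at most $1$, $K_j\to0$ and $\Gamma_j\to\Gamma_\infty<\infty$. We must show that $\Gamma_\infty\ge3\pi^2$. By exhaustion, we may assume the data are admissible with $U=d_o^2$ for some $o\in\Omega_j$. We pass to subsequences freely.

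*Almost affine coordinates.* For $y\in\Omega_j$, let $v_y=\exp_o^{-1}y$ and
$$l_y=\tfrac12\big(d_o^2-d_y^2+d(o,y)^2\big).$$
By (2.3), $|\nabla^2l_y|\le CK_j$. Also $l_y(o)=0$ and $\nabla l_y(o)=v_y$. Therefore $l_y(z)=\langle v_y,v_z\rangle+o(1)$, and so $d(y,z)=|v_y-v_z|+o(1)$.

The sets $\{v_y\}\subset\mathbb R^n$ converge to a set spanning a subspace $\mathbb R^d$. Linear combinations of $d$ of the functions $l_y$ then give maps $x:\Omega_j\to\mathbb R^d$ with
$$|\nabla^2x|=o(1),\qquad\langle\nabla x_a,\nabla x_b\rangle=\delta_{ab}+o(1),\qquad d_o^2=|x|^2+o(1).$$
Their images have diameter at most $1+o(1)$. For fixed $p\in\mathbb R^d$, the function $U_p=\frac12d_o^2-p\cdot x+\frac12|p|^2$ satisfies
$$U_p=\tfrac12|x-p|^2+o(1),\qquad\operatorname{Hess}U_p=g+o(1). \tag{6.1}$$

*The limit measure.* Let $\mu^j=\mu_{m_j}$, where $m_j^2=C\sqrt{K_j}\to0$. The gap of $\mu^j$ tends to $\Gamma_\infty$, and (1.1) gives
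$$\int S(X,X)\ge-o(1)\big(\|X\|^2+\|\nabla X\|^2\big).$$
For fixed $t>0$ and $p$, apply this to $e^{-tU_p/2}X$. By (6.1) and the argument for (2.7), the measure $e^{-tU_p}\mu^j$ has spectral gap at least $t-o(1)$.

Let $\omega$ be the weak limit of $x_\#\mu^j$. Let $G_t$ be the Gaussian density with variance $1/t$. Put $\omega_t=G_t*\omega$ and $\omega^p=G_t(\cdot-p)\,\omega/\omega_t(p)$. The gap estimate gives $\operatorname{Cov}(\omega^p)\le1/t$, so
$$\operatorname{Hess}\log\omega_t=t^2\operatorname{Cov}(\omega^p)-t\le0.$$
Letting $t\to\infty$, we see that $\omega$ is log-concave. By Borell's theorem, it has a log-concave density on its affine hull. Its support $\mathcal C$ is convex, with diameter at most $1$.

*Convergence of eigenvalues.* We use Gaussian smoothing, as in Klartag–Putterman [KP]. Let $a_j$ be bounded in $H^1(\mu^j)$. The images under $x$ of $a_j\mu^j$, $a_j^2\mu^j$ and $|\nabla a_j|^2\mu^j$ converge to measures $a\omega$, $\mathfrak m\ge a^2\omega$ and $\mathfrak e$.

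Put $a_t(p)=\int a\,d\omega^p$, so that $\nabla a_t=t\operatorname{Cov}_{\omega^p}(a,x)$. The gap estimate and the Cauchy–Schwarz inequality give
$$G_t*\mathfrak m-a_t^2\omega_t\le\frac{G_t*\mathfrak e}t,\qquad|\nabla a_t|^2\omega_t\le G_t*\mathfrak e.$$
Integrate these in $p$. Since $\int a_t^2\omega_t\le\int a^2d\omega$, the first shows that $\mathfrak m=a^2\omega$. It also shows that $G_t*a_t\to a$ in $L^2(\omega)$. The second shows that these smooth functions have energy at most the mass of $\mathfrak e$. Hence $a\in H^1(\omega)$ and
$$\int|\nabla a|^2d\omega\le\lim\int|\nabla a_j|^2d\mu^j.$$
Conversely, smooth functions on the affine hull pull back by $x$ with converging norms and energies.

By the min–max principle, for every continuous $P$ the eigenvalues of $-\Delta_{\mu^j}+P(x)$ converge to those of $-\Delta_\omega+P$. In particular, $\mathcal C$ is not a point, and $-\Delta_\omega$ has gap $\Gamma_\infty$.

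*Conclusion.* For $p\in\mathcal C$, the function $U_p$ becomes admissible after adding $o(1)$ and multiplying by $1+o(1)$. Apply (1.1) and (2.7) to it, with $m^2=2\tau^2$ and $\tau>0$ fixed. In the limit, $-\Delta_\omega+\tau^2|x-p|^2$ has gap at least $2\tau$. Lemma A.1 now gives $\Gamma_\infty\ge3\pi^2$. $\square$

## 7. Proof of Theorem 1.3

In this section all constants are absolute. The length scale $s$ below is the analogue of the one Jerison [J] used for planar convex domains.

Rescale so that $\max\rho=\rho(p)=1$, and put $\psi=\sin(\pi\rho/2)$. Since $-\Delta\psi\ge\frac{\pi^2}4\psi$,
$$\int|\nabla\theta|^2-\frac{\pi^2}4\theta^2\ge\int\psi^2|\nabla(\theta/\psi)|^2,\qquad\theta\in H^1_0. \tag{7.1}$$
As $\psi$ is concave, $(\Omega,\psi^2dA)$ is a $CD(0,4)$ space, so its spectral gap is at least $\pi^2/D^2$ [CM]. Hence
$$E:=\lambda_2-\pi^2/4\ge\pi^2/D^2.$$
We may therefore assume $\Gamma\le E/2$, that is, $\lambda_1-\pi^2/4\ge E/2$. Then $\Omega$ is a disc. Otherwise Gauss–Bonnet makes it flat with geodesic boundary, and $\psi$ is an eigenfunction.

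Cheng's comparison theorem gives $\lambda_1<6$, so $\lambda_2<11$. Let $u_1,u_2$ be normalized eigenfunctions, and let $\theta_\pm$ be the normalized positive and negative parts of $u_2$. By (2.1), each of these four functions has mass less than $1/200$ outside the convex set $\Omega_1=\{\rho\ge1/100\}$.

Suppose first that $\operatorname{diam}\Omega_1\le L_0$, for a large constant $L_0$ chosen below. By Harnack's inequality, $u_1$ is comparable to a constant on $\Omega_1$. The Poincaré inequality on $\Omega_1$ gives
$$\Gamma=\int u_1^2|\nabla(u_2/u_1)|^2\ge c\inf_t\int_{\Omega_1}(u_2-tu_1)^2\ge c/2.$$
Since $D\ge1$, this case is proved. From now on $\operatorname{diam}\Omega_1>L_0>6$.

**Lemma 7.1.** *(a) $|B(x,r)|\ge r^2/3$ for $r\le\rho(x)$.*

*(b) $|B(p,r)|\le Cr$ for all $r$.*

*(c) Let $\gamma$ be a minimizing geodesic of length $\ell\ge20$ on which $\rho\ge1-\eta\ge\frac12$. Put $\kappa=\pi/(2-2\eta)$, and let $u=\cos(\kappa d_\gamma)$ where $d_\gamma<1-\eta$, with $u=0$ elsewhere. If $\zeta$ is a Lipschitz function of $d_{\gamma(0)}$ supported in $[2,\ell-2]$, then*
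$$\int|\nabla(\zeta u)|^2\le\int(\kappa^2\zeta^2+|\nabla\zeta|^2)u^2. \tag{7.2}$$
*The support of $\zeta u$ has area at most $2\ell$, and $\lambda_1\le\pi^2/4+C(\eta+\ell^{-2})$.*

*Proof.* (a) Let $\gamma$ be a minimizing geodesic of length $3$ from $x$, and $\beta$ a shortest segment from $x$ to $\partial\Omega$. For $t<\rho(x)$, the point $\gamma(3)$ is joined to $\partial\Omega$ outside $\bar B(x,t)$, because $\rho\le1$. So $\gamma(t)$ and $\beta(t)$ lie on the boundary of one component of $\Omega\setminus\bar B(x,t)$. That boundary is connected, since a disc is unicoherent.

By concavity, $\rho(\gamma(t))-\rho(\beta(t))\ge2t/3$. Hence $\partial B(x,t)$ has length at least $2t/3$. Integrate in $t$.

(b) At the maximum point $p$, zero is a convex combination of at most three initial directions $\xi$ of shortest segments to $\partial\Omega$. Suppose the geodesic from $p$ in direction $v$ is minimizing up to time $t$. Concavity of $\rho$ gives $\langle\xi,v\rangle\le1/t$ for each $\xi$. So $|\langle\xi,v\rangle|\le2/t$ for the $\xi$ of largest weight. Such directions $v$ have measure at most $C/t$, and the polar Jacobian is at most $t$. Integrate in $t$.

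(c) On the support of $\zeta u$, the nearest point of $\gamma$ is interior to $\gamma$. The Jacobian of the normal exponential map starts at $1$ with zero derivative and is concave. This gives the area bound, and also $\Delta d_\gamma\le0$ weakly off $\gamma$. Hence $-\Delta u\le\kappa^2u$, which implies (7.2). For the last assertion, take $\zeta=1$ on the middle half with $|\nabla\zeta|\le C/\ell$. Then $\int\zeta^2u^2\ge c\ell$ by (a). $\square$

*Proof of Theorem 1.3.* There is a geodesic from $p$ of length at least $L_0/2$. Apply Lemma 7.1(c) to its initial segment of length $L_0^{1/3}$. By concavity of $\rho$, we obtain $E\le CL_0^{-2/3}$. So $s=E^{-1/2}$ is as large as we wish.

Let $\Omega_2=\{\rho\ge1-E\}$. Suppose a point of $\Omega_2$ is at distance $\ell>Ls$ from $p$. The same argument on an initial segment of length $Ls$ gives
$$E/2\le CE\big(Ls/\ell+L^{-2}\big).$$
Fixing $L$ large, we conclude that $\Omega_2\subset B(p,Cs)$.

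Almost every $x$ lies on a unique maximal normal segment realizing the distance to $\partial\Omega$. Let $l(x)\le1$ be its length. The Jacobian is nonincreasing along these segments, so the one-dimensional Poincaré inequality gives $\lambda_2\ge\frac{\pi^2}4\int\theta_\pm^2/l^2$. Hence $\int(1-l)\theta_\pm^2\le E/4$. Each of $\theta_\pm$ thus has at least half of its mass in $\Sigma=\Omega_1\cap\{l\ge1-E\}$.

For $x\in\Omega_1$, put $B_x=B(x,r_0)$ with $r_0=1/400$, and write $h_x$ for the average of a function $h$ on $B_x$. These balls have area comparable to $1$, and $\psi\ge c$ on their triples. If $\gamma\subset\Omega_1$ is a minimizing geodesic of length $\ell$ from $x$ to $y$, chaining the Poincaré inequality gives
$$\int_{B_x}|h-h_x|^2\le C\int_{3B_x}|\nabla h|^2,\qquad|h_x-h_y|^2\le C(1+\ell)\int_{\{d_\gamma<3r_0\}}|\nabla h|^2. \tag{7.3}$$
Put $a_\pm=\theta_\pm/\psi$. By (7.1), $\int\psi^2|\nabla a_\pm|^2\le s^{-2}$. By Lemma 7.1(a) and (b), $\Sigma$ is covered by at most $Cs$ balls $B_x$ with $x\in\Sigma$. So $\int_{B_x}a_\pm^2\ge c/s$ for some $x=x_\pm\in\Sigma$.

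Let $p_\pm\in\Omega_2$ be the endpoint of the normal segment through $x_\pm$. Let $\gamma:[0,\ell]\to\Omega_2$ be a minimizing geodesic from $p_+$ to $p_-$; then $\ell\le Cs$. By (7.3) and Chebyshev's inequality, there is a constant $\varepsilon>0$ such that
$$\theta_+\ge cs^{-1/2}\ \text{ on three quarters of }B_{\gamma(t)}\qquad\text{for }t\le\varepsilon s. \tag{7.4}$$
The same holds for $\theta_-$ when $t\ge\ell-\varepsilon s$. Since $\theta_+\theta_-=0$, we have $\ell>2\varepsilon s$.

Let $v=E(-\Delta-\lambda_1+E)^{-1}\theta_+$. As in Section 5,
$$v\ge\tfrac23\theta_+,\qquad\|v-\theta_+\|^2\le\Gamma/E.$$
Take $\theta=\zeta u$ from Lemma 7.1(c), with $\eta=E$, $\zeta=1$ on $[\varepsilon s/4,\ell-\varepsilon s/4]$, and $|\nabla\zeta|\le C/s$. By (2.2) and (7.2),
$$\int\theta^2|\nabla\log(v/\theta)|^2\le CE\ell\le C/s.$$
We have $\frac12\le\theta\le1$ within distance $3r_0$ of $\gamma([\varepsilon s/2,\ell-\varepsilon s/2])$. Apply (7.3) to $h=\log(v/\theta)$, starting from (7.4) at $t=\varepsilon s/2$. It follows that $v\ge cs^{-1/2}$ on three quarters of $B_{\gamma(t)}$ for every $t$ in that interval.

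There are at least $cs$ disjoint such balls with $t\ge\ell-\varepsilon s$. On half of each, $v\theta_-\ge c/s$. Therefore
$$c\le\int v\theta_-=\int(v-\theta_+)\theta_-\le(\Gamma/E)^{1/2}.$$
Thus $\Gamma\ge cE\ge c/D^2$. $\square$

## Appendix A. Recognizing a convex potential

In this appendix, we prove the Euclidean statement used in Section 6.

**Lemma A.1.** *Let $\omega=\psi^2dx$ be a log-concave probability measure whose support is a convex body $\mathcal C\subset\mathbb R^d$ of diameter at most $1$. Suppose that $-\Delta_\omega+\tau^2|x-p|^2$ has gap at least $2\tau$ for all $\tau>0$ and $p\in\mathcal C$. Then $-\Delta_\omega$ has gap at least $3\pi^2$.*

*Proof.* Let $\Lambda_\tau(p)$ be the first eigenvalue, and put $V_\tau=\Lambda_\tau-d\tau$. For a unit vector $e$, the variance of $e\cdot x$ in the ground state is at most $1/(2\tau)$. Second order perturbation theory gives
$$\partial_e^2\Lambda_\tau\ge2\tau^2-8\tau^4(2\tau)^{-2}=0.$$
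So $V_\tau$ is convex on the interior of $\mathcal C$.

Since $\log\psi$ is concave, in the interior we can write $\Delta\psi/\psi=V\,dx-\beta$, where $V\in L^1_{\rm loc}$ and $\beta\ge0$ is a singular measure. Let $p$ be a Lebesgue point of $V$ at which $\beta$ has zero density. We claim that $V_\tau(p)\to V(p)$ as $\tau\to\infty$. Constants may now depend on $\omega$ and $p$.

Let $\theta/\psi$ be the normalized positive ground state. A bump function shows that $\Lambda_\tau(p)\le C\tau$. So half of the mass of $\theta^2$ lies within $C\tau^{-1/2}$ of $p$. The local maximum principle gives $\theta\le C\tau^{d/4}$ near $p$.

Let $\chi=\zeta e^{-\tau|x-p|^2/2}$, where $\zeta$ is a fixed cutoff equal to $1$ near $p$. Then $\int\theta\chi\ge c\tau^{-d/4}$. Testing the eigenvalue equation against $\chi/\psi$ gives
$$V_\tau(p)\int\theta\chi=\int\theta\chi\,(V\,dx-d\beta)+O(e^{-c\tau}).$$
The probability densities $\theta\chi/\int\theta\chi$ are at most $C\tau^{d/2}\chi$, so the claim follows.

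By convexity, $V_\tau\to V$ locally uniformly, after changing $V$ on a null set. Moreover, $V$ is convex, and $V_\tau\ge-C$ on the interior of $\mathcal C$ for large $\tau$.

Next let $\gamma(y)=(\tau/\pi)^{d/2}e^{-\tau|y|^2}$ and $\varrho=\gamma*\omega$. The barycenter of $\gamma(\cdot-p)\,\omega$ is the interior point
$$\bar x(p)=p+\frac{\nabla\log\varrho(p)}{2\tau}.$$
Use $\gamma(\cdot-p)^{1/2}$ as a test function for $\Lambda_\tau(\bar x(p))$. This gives
$$\Lambda_\tau(\bar x(p))\,\varrho(p)\le2\tau^2\int|x-p|^2\gamma(x-p)\,d\omega-|\nabla\sqrt\varrho\,|^2(p).$$
Integrating over $p\in\mathbb R^d$,
$$\int|\nabla\sqrt\varrho\,|^2+\int V_\tau(\bar x(p))\,\varrho(p)\,dp\le0.$$
Thus $\sqrt\varrho$ is bounded in $H^1(\mathbb R^d)$, and so $\psi\in H^1_0(\mathcal C)$. The law of $\bar x$ under $\varrho\,dp$ tends to $\omega$, so Fatou's lemma gives $\int|\nabla\psi|^2+V\psi^2\le0$.

On the other hand, $-\Delta\psi+V\psi=\psi\beta\ge0$, so the Dirichlet operator $-\Delta+V$ is nonnegative. Hence $\psi$ is its ground state, and its gap equals that of $-\Delta_\omega$. Apply the theorem of Andrews–Clutterbuck on smooth strictly convex subdomains, with $V$ mollified, and pass to the limit. This gives the bound $3\pi^2$. $\square$

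## References

[A] B. Andrews, *Moduli of continuity, isoperimetric profiles, and multi-point estimates in geometric heat equations*, Surveys in Differential Geometry 19 (2014), 1–47.

[AC] B. Andrews and J. Clutterbuck, *Proof of the fundamental gap conjecture*, J. Amer. Math. Soc. 24 (2011), 899–916.

[BGL] D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[CM] F. Cavalletti and A. Mondino, *Sharp geometric and functional inequalities in metric measure spaces with lower Ricci curvature bounds*, Geom. Topol. 21 (2017).

[CG] J. Cheeger and D. Gromoll, *On the structure of complete manifolds of nonnegative curvature*, Ann. of Math. 96 (1972).

[C] G. Cho, *Log-concavity and fundamental gaps on complex projective domains*, arXiv:2610.35431.

[DSW] X. Dai, S. Seto and G. Wei, *Fundamental gap estimate for convex domains on sphere: the case $n=2$*, Comm. Anal. Geom. 29 (2021).

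[GW] R. Greene and H. Wu, *$C^\infty$ convex functions and manifolds of positive curvature*, Acta Math. 137 (1976).

[HW] C. He and G. Wei, with an appendix by Q. S. Zhang, *Fundamental gap of convex domains in the spheres*, Amer. J. Math. 142 (2020).

[J] D. Jerison, *The diameter of the first nodal line of a convex domain*, Ann. of Math. 141 (1995).

[KN] G. Khan and X. H. Nguyen, *Negative curvature constricts the fundamental gap of convex domains*, arXiv:2211.06404.

[KNTW] G. Khan, X. H. Nguyen, M. Tuerkoen and G. Wei, *Log-concavity and fundamental gaps on surfaces of positive curvature*, arXiv:2211.06403.

[KT] G. Khan and M. Tuerkoen, *Spectral gap estimates on conformally flat manifolds*, arXiv:2404.15645.

[KTW] G. Khan, M. Tuerkoen and G. Wei, *Modulus of concavity and fundamental gap estimates on surfaces*, arXiv:2306.06053.

[KP] B. Klartag and E. Putterman, *Spectral monotonicity under Gaussian convolution*, Ann. Fac. Sci. Toulouse Math. 32 (2023).

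[MMS] D. Matthes, R. McCann and G. Savaré, *A family of nonlinear fourth order equations of gradient flow type*, Comm. Partial Differential Equations 34 (2009).

[OSW] K. Oden, C.-J. Sung and J. Wang, *Spectral gap estimates on compact manifolds*, Trans. Amer. Math. Soc. 351 (1999).

[P] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

[SC] L. Saloff-Coste, *Aspects of Sobolev-Type Inequalities*, Cambridge University Press, 2002.

[SWW] S. Seto, L. Wang and G. Wei, *Sharp fundamental gap estimate on convex domains of sphere*, J. Differential Geom. 112 (2019), 347–389.

[SWYY] I. M. Singer, B. Wong, S.-T. Yau and S. S.-T. Yau, *An estimate of the gap of the first two eigenvalues in the Schrödinger operator*, Ann. Scuola Norm. Sup. Pisa 12 (1985).

[X] Y. Xia, *Log-concavity of first Dirichlet eigenfunctions on $\mathbb{CP}^2$*, arXiv:2609.22659.
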